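\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\declaretheorem{theorem}
\declaretheorem[numberwithin=section]{lemma}
\declaretheorem{proposition}
\declaretheorem{corollary}
\theoremstyle{definition}
\declaretheorem[sibling=lemma]{definition}

\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Aff}{\operatorname{Aff}}

\begin{document}

\centerline{\Large\bf Powers and equations in bucolic groups}

\bigskip\bigskip\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize {\bf Abstract.} Wise asked whether any two elements of a CAT(0)
group, or of an automatic group, have powers generating a free or an abelian
subgroup. The CAT(0) counterexamples of Leary and Minasyan are not biautomatic.
We give a negative answer for automatic groups. Our counterexample is a
torsion-free cocompact lattice in a product of two trees, so it is at once
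CAT(0) cubical, systolic, bucolic and biautomatic. It contains two elements, any
nonzero powers of which generate a group that contains $F_2\times F_2$ and is
not residually finite. We also construct a lattice in a product of two trees
over which the solvability of finite systems of equations is undecidable.}

\section{Introduction}

Combinatorial theories of nonpositive curvature aim to deduce algebraic
properties of a group from local conditions on a complex. The best known ones
concern CAT(0) cubical complexes and systolic complexes, and the bucolic
complexes of Bre\v sar, Chalopin, Chepoi, Gologranc and Osajda \cite{BCCGO}
include both. Call a group \emph{cubical}, \emph{systolic} or \emph{bucolic} if
it acts geometrically on a complex of that kind. A basic problem is to decide
which theorems about hyperbolic groups, once allowance is made for abelian
subgroups, remain true for these groups.

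This article treats two such theorems. The first is the \emph{power
alternative}: for any elements $g,h$ there is $n\ge1$ such that
$\langle g^n,h^n\rangle$ is free or abelian. The second is the existence of an
algorithm deciding whether a finite system of equations has a solution. Both
hold in hyperbolic groups and in right-angled Artin groups. Wise
\cite[Question 2.7]{Bes} asked whether the first holds in all CAT(0) groups and
in all automatic groups. Leary and Minasyan \cite{LM} found CAT(0)
counterexamples, but these are not biautomatic, and hence neither cubical nor
systolic (see Section~\ref{s:related} for more on earlier work).

We show that both theorems fail already for groups that are simultaneously
cubical and systolic. For an odd prime $p$, put
\begin{equation}\label{e:pres}
\Gamma_p=\bigl\langle\, a_x,\ b_y\ \ (x,y\in\FF_p)\ \bigm|\
a_x\,b_y=b_{x-y}\,a_{x+y}\ \ (x,y\in\FF_p)\,\bigr\rangle .
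\end{equation}
The smallest of these groups has six generators and nine relations. We write
$F_2$ for the free group of rank two.

\begin{restatable}{theorem}{thpowers}\label{t:powers}
The group $\Gamma_p$ acts freely and cocompactly on a product of two regular
trees. For all nonzero integers $m,n$, the subgroup
$\langle a_0^m,b_1^n\rangle$ contains $F_2\times F_2$ and is not residually
finite.
\end{restatable}

A group acting in this way, preserving the factors, is cubical. It is therefore
bucolic \cite{BCCGO} and biautomatic \cite{NR}. It is also systolic \cite{EP}
and hierarchically hyperbolic \cite{BHS}. This answers the part of Wise's
question that concerns automatic groups.

\begin{corollary}\label{c:wise}
The power alternative fails for a torsion-free group that is cubical, systolic,
bucolic, biautomatic and hierarchically hyperbolic.
\end{corollary}

By Theorem~\ref{t:powers}, the alternative cannot be repaired by allowing the
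powers to generate a right-angled Artin group, a virtually special group or a
linear group. All these groups, when finitely generated, are residually finite.
In higher dimensions, arbitrarily large direct products survive the passage to
powers.

\begin{restatable}{theorem}{thrank}\label{t:rank}
For every $r\ge1$ there is a group acting freely and cocompactly on a product of
$2r$ regular trees, with elements $g,h$ such that $\langle g^m,h^n\rangle$
contains a direct product of $2r$ copies of $F_2$ for all nonzero integers
$m,n$.
\end{restatable}

The same presentation gives our result on equations. In $\Gamma_3$ one can add
two positive words letter by letter. After four more generators are adjoined,
this addition can be expressed by equations.

\begin{restatable}{theorem}{thequations}\label{t:equations}
There is a group $\Lambda$ acting freely and cocompactly on a product of two
$10$-regular trees, preserving the factors, such that no algorithm decides
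whether a finite system of equations with constants in $\Lambda$ has a solution
in $\Lambda$.
\end{restatable}

Thus the Diophantine problem is undecidable in a CAT(0) group that belongs to
all the classes listed in Corollary~\ref{c:wise}.

The groups $\Gamma_p$ come from a known source, the bireversible automata that
generate lamplighter groups. The new point in Theorem~\ref{t:powers} is that a
\emph{law} satisfied by the automaton group produces commuting elements inside
every subgroup $\langle a_0^m,b_1^n\rangle$, whatever the exponents. This method
says nothing about the power alternative for arithmetic lattices in products of
trees. We also do not know whether equations are decidable in $\Gamma_3$ itself.

\medskip\noindent
{\bf Article's structure.} Section~\ref{s:prel} fixes the terminology and
records the standard facts that we use. Section~\ref{s:related} describes
earlier work. In Section~\ref{s:affine} we represent $\Gamma_p$ by affine maps
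and obtain two commuting normal subgroups. Theorems~\ref{t:powers}
and~\ref{t:rank} are proved in Section~\ref{s:powers}, and
Theorem~\ref{t:equations} in Section~\ref{s:equations}.

\section{Preliminaries}\label{s:prel}

\subsection{Square complexes and products of trees}\label{s:squares}

We write $F_A$ for the free group on a set $A$, and $|w|$ for the length of a
reduced word $w$. Our convention for commutators is $[g,h]=ghg^{-1}h^{-1}$.

\begin{definition}[Complete square presentations]
Let $A,B$ be disjoint finite sets. A presentation with generators $A\cup B$ is a
\emph{complete square presentation} if every relator has the form $aba'b'$, with
$a,a'\in A^{\pm1}$ and $b,b'\in B^{\pm1}$, and the link of the vertex of the
presentation complex is the complete bipartite graph with parts $A^{\pm1}$ and
$B^{\pm1}$.
\end{definition}

Let $\Gamma$ be a group with such a presentation. The following facts are
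standard; see \cite{BM,Wise}.

\begin{itemize}
\item[(F1)] The groups $F_A$ and $F_B$ embed in $\Gamma$. The universal cover of
the presentation complex is the product $T_A\times T_B$ of their Cayley trees.
The group $\Gamma$ acts on it freely, preserving the factors, and transitively
on vertices.
\item[(F2)] Let $o_A\in T_A$ and $o_B\in T_B$ be the base vertices. Then $F_A$
is the stabilizer of $o_B$, and it acts on $T_A$ in the usual way. Likewise,
$F_B$ is the stabilizer of $o_A$, and it acts on $T_B$ in the usual way.
\item[(F3)] Every element of $\Gamma$ can be written uniquely as $wv$ and
uniquely as $v'w'$, with $w,w'\in F_A$ and $v,v'\in F_B$. These four words label
the sides of a rectangle in $T_A\times T_B$. In particular $|w|=|w'|$ and
$|v|=|v'|$.
\end{itemize}

Suppose that every relation has the form $ab=b'a'$ with $a,a'\in A$ and
$b,b'\in B$. Then opposite sides of a square have the same orientation, and we
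obtain one more fact.

\begin{itemize}
\item[(F4)] In (F3), the reduced words $v$ and $v'$ have the same sequence of
exponents $\pm1$, and so do $w$ and $w'$.
\end{itemize}

The next two lemmas also hold with $A$ and $B$ interchanged.

\begin{lemma}\label{l:ray}
Let $g\in F_A$ and $h\in F_B$, and let $o$ be a vertex of $T_B$. If $g$ fixes
$h^jo$ for all $j\ge0$, then $g$ commutes with $h^s$ for some $s\ge1$.
\end{lemma}

\begin{proof}
Each conjugate $h^{-j}gh^j$ fixes $o$. Since $h$ fixes $o_A$, each conjugate
moves $o_A$ by exactly $|g|$. The action on the locally finite complex
$T_A\times T_B$ is free, so only finitely many elements have these two
properties. Hence two of the conjugates coincide.
\end{proof}

\begin{lemma}\label{l:axes}
If $\gamma\in\Gamma$ commutes with two noncommuting elements $w_1,w_2\in F_A$,
then $\gamma$ fixes pointwise the axes of $w_1$ and $w_2$ in $T_A$.
\end{lemma}

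\begin{proof}
The element $\gamma$ preserves each axis and its orientation, so it acts on each
axis by a translation. The axes of noncommuting elements of a free group have
bounded intersection. Thus the projection of either axis to the other is a
nonempty bounded $\gamma$-invariant set, and both translations are trivial.
\end{proof}

\subsection{Equations and tilings}

An \emph{equation} over a group $G$ has the form $W=1$, where $W$ is a word in
unknowns, their inverses and elements of $G$.

\begin{definition}[Diophantine sets]
A subset of $G^k$ is \emph{Diophantine} if it is a coordinate projection of the
solution set of a finite system of equations over $G$.
\end{definition}

Conjunctions of Diophantine conditions are Diophantine. So are the conditions
obtained from them by existential quantification, or by substituting words for
unknowns.

A \emph{Wang tile} is a unit square with a color on each of its north, south,
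east and west sides. In a \emph{tiling}, translates of the given tiles are
placed on the square grid so that the colors of adjacent sides agree. We use the
following undecidable problem of Kari \cite{Kari}.

\smallskip\noindent
{\it Finite tiling problem:} given a finite set of Wang tiles containing a
\emph{blank} tile, all of whose sides are white, decide whether there is a
tiling of the plane in which the set of nonblank positions is finite and
nonempty.

\smallskip\noindent
Equivalently, one asks for a tiled rectangle with white boundary that contains a
nonblank tile.

\section{Related work}\label{s:related}

The power alternative for hyperbolic groups is due to Gromov \cite{Gr}. Baudisch
\cite{Bau} proved that two elements of a right-angled Artin group generate a
free or an abelian group. Hence the alternative holds for all subgroups of groups
that virtually embed in right-angled Artin groups. Koberda \cite{Kob} proved it
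for mapping class groups. Hagen, Martin and Sartori \cite{HMS} give combination
theorems and an account of the known cases. The counterexamples of Leary and
Minasyan \cite{LM} are lattices in the product of a tree and a Euclidean space,
and they depend on a rotation of infinite order. To our knowledge, no automatic
or cubical counterexample was known.

Lattices in products of trees have long been the natural test case. Wise
\cite{Wise} found \emph{anti-tori} in them, that is, pairs $g\in F_A$,
$h\in F_B$ with no commuting nonzero powers. Whether such pairs generate free
groups was studied by Rattaggi \cite{Rat}. The closest earlier result that we
know is due to I.~Bondarenko and N.~Bondarenko \cite{BB}. In quaternionic
lattices of characteristic $p$, they found pairs for which
$\langle g^{p^j},h^{p^j}\rangle$ is neither free nor abelian for any $j$.
Theorem~\ref{t:powers} covers all exponents, in a different lattice.

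Glasner and Mozes \cite{GM} related complete square presentations to
bireversible automata. Bondarenko, D'Angeli and Rodaro \cite{BDR} found such an
automaton generating $(\mathbb Z/3)\wr\mathbb Z$. Skipper and Steinberg
\cite{SS} obtained many more from affine maps of power series rings. The
presentation \eqref{e:pres} and the representation in Section~\ref{s:affine} are
of this kind, and we claim no novelty for them. Burger and Mozes \cite{BM} used
an unfaithful action on one tree to disprove residual finiteness, and Bondarenko
and Kivva \cite{BK} developed this for automata. For the subgroups generated by
powers we adapt an argument of Caprace, Kropholler, Reid and Wilson \cite{CKRW}.

Equations are decidable over free groups by Makanin \cite{Mak}. They are
decidable over hyperbolic groups by Rips and Sela \cite{RS} and Dahmani and
Guirardel \cite{DG}, and over right-angled Artin groups by Diekert and Muscholl
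\cite{DM}. Ciobanu, Holt and Rees \cite{CHR} treat groups that are virtually
direct products of hyperbolic groups. These include the reducible cocompact
lattices in products of two trees, and Theorem~\ref{t:equations} shows that
reducibility cannot be dropped. The strategy of reaching undecidability by adding
a further relation to word equations goes back to B\"uchi and Senger \cite{BS}.

\section{The groups $\Gamma_p$}\label{s:affine}

In this section $A=\{a_x:x\in\FF_p\}$ and $B=\{b_y:y\in\FF_p\}$.

\begin{lemma}\label{l:complete}
The presentation \eqref{e:pres} is a complete square presentation.
\end{lemma}

\begin{proof}
The square of the relation $a_xb_y=b_{x-y}a_{x+y}$ has one corner for each of
the four combinations of an initial or terminal end of an $A$-edge with an
initial or terminal end of a $B$-edge. The index pairs at these corners are
\[
(x,y),\qquad (x+y,y),\qquad (x+y,x-y),\qquad (x,x-y).
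\]
As $p$ is odd, each of these expressions defines a bijection of $\FF_p^2$. So
every possible corner occurs exactly once.
\end{proof}

Let $\Aff$ be the group, under composition, of the maps $Y\mapsto\lambda Y+\mu$
of the field $\FF_p(t)$, with $\lambda\ne0$. Its commutator subgroup consists of
translations, so $\Aff$ is metabelian. Every nontrivial translation has order
$p$. Put
\[
u=\frac{2t-1}{1-t},\qquad
\rho(a_x)(Y)=uY+\frac{x}{1-t},\qquad
\rho(b_y)(Y)=tY+y .
\]
Both $\rho(a_x)\rho(b_y)$ and $\rho(b_{x-y})\rho(a_{x+y})$ send $Y$ to
\[
tuY+\frac{x+(2t-1)y}{1-t}.
\]
Hence $\rho$ extends to a homomorphism $\Gamma_p\to\Aff$. Define
\[
K_A=F_A\cap\ker\rho,\qquad K_B=F_B\cap\ker\rho .
\]

\begin{lemma}\label{l:kernel}
The subgroups $K_A$ and $K_B$ are normal in $\Gamma_p$, and they generate their
direct product. Every element of $K_A$ commutes with a finite index subgroup
of $F_B$.
\end{lemma}

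\begin{proof}
Let $w\in K_A$ and $y\in\FF_p$. By (F3) and (F4), $wb_y=b_{y'}w'$ for some
$y'\in\FF_p$ and $w'\in F_A$ with $|w'|=|w|$. Applying $\rho$ and evaluating at
$Y=0$ gives
\[
y=t\,\rho(w')(0)+y'.
\]
The functions $u^{\pm1}$ and $1/(1-t)$ are regular at $t=0$, and therefore so is
$\rho(w')(0)$. Setting $t=0$ gives $y=y'$. Thus $b_y^{-1}wb_y=w'$ lies in $K_A$
and has the same length as $w$.

Conjugation by $b_y$ therefore maps the finite set of elements of $K_A$ of a
given length injectively into itself. So it permutes this set. It follows that
$F_B$ normalizes $K_A$ and acts on it with finite orbits. Since $F_A$ also
normalizes $K_A$, this subgroup is normal in $\Gamma_p$.

The argument for $K_B$ uses the zero $t=1/2$ of $u$. If $v\in K_B$ and
$va_x=a_{x'}v'$, then
\[
\frac{x}{1-t}=u\,\rho(v')(0)+\frac{x'}{1-t}.
\]
Here $\rho(v')(0)$ is a Laurent polynomial in $t$. Setting $t=1/2$ gives $x=x'$,
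and we conclude as before that $K_B$ is normal. Finally, $K_A\cap K_B=1$ by
(F3), and normal subgroups with trivial intersection commute.
\end{proof}

\begin{lemma}\label{l:antitorus}
For nonzero $m,n$, the only fixed point of $\rho(a_0^m)$ is $0$, and the only
fixed point of $\rho(b_1^n)$ is $1/(1-t)$. In particular, $a_0^m$ and $b_1^n$ do
not commute.
\end{lemma}

\begin{proof}
The stated points are fixed by $\rho(a_0)$ and $\rho(b_1)$, respectively. There
are no other fixed points, since the multipliers $u^m$ and $t^n$ differ from $1$.
Two commuting maps, each with a unique fixed point, have the same fixed point.
\end{proof}

\section{Subgroups generated by powers}\label{s:powers}

\subsection{Products of two trees}

We begin with the following result.

\thpowers*

It is a special case of a statement about all anti-tori in $\Gamma_p$.

\begin{proposition}\label{p:dichotomy}
Let $g\in F_A$ and $h\in F_B$ be elements of $\Gamma_p$ such that no nonzero
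power of $g$ commutes with a nonzero power of $h$. Then $H=\langle g,h\rangle$
contains $F_2\times F_2$ and is not residually finite.
\end{proposition}

\begin{proof}
\emph{Step 1: the free groups $H\cap F_A$ and $H\cap F_B$ are nonabelian.}
The element $g$ fixes $o_B$, so it permutes the finite sphere about $o_B$ that
contains $ho_B$. Some power $g^s$, $s\ge1$, therefore fixes $ho_B$. By (F2),
\begin{equation}\label{e:conj}
h^{-1}g^sh\in H\cap F_A .
\end{equation}
Suppose that $H\cap F_A$ is abelian, and hence cyclic. Then $h^{-1}g^ih=g^j$ for
some nonzero $i,j$. Comparing translation lengths in $T_A$ gives $j=\pm i$. So
$h^2$ commutes with $g^i$, contrary to the hypothesis. The argument for
$H\cap F_B$ is symmetric.

\smallskip
\emph{Step 2: $H$ contains $F_2\times F_2$.}
A nontrivial normal subgroup of a nonabelian free group is nonabelian. Hence the
second derived subgroups of $H\cap F_A$ and $H\cap F_B$ are nonabelian free
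groups. As $\Aff$ is metabelian, they lie in $K_A$ and $K_B$, respectively. By
Lemma~\ref{l:kernel}, they generate their direct product.

\smallskip
\emph{Step 3: $H$ is not residually finite.}
Choose noncommuting $k_1,k_2\in H\cap K_A$, and let $Z$ be their common
centralizer in $H$. By Lemma~\ref{l:axes}, $Z$ fixes a vertex $o$ of $T_A$. By
Lemma~\ref{l:kernel}, $Z$ contains a finite index subgroup of $H\cap F_B$, which
is the stabilizer of $o_A$ in $H$. Since $T_A$ is locally finite, all its vertex
stabilizers in $H$ are commensurable. So $Z$ has finite index in the stabilizer
of $o$, and $Z$ is commensurable with each of its conjugates in $H$.

Suppose that $H$ is residually finite. Then centralizers are closed in the
profinite topology of $H$. For $\gamma\in\{g^{\pm1},h^{\pm1}\}$, the subgroup
$Z\cap\gamma Z\gamma^{-1}$ is closed and has finite index in $Z$, so it is open
in $Z$. Hence there is a finite index normal subgroup $N$ of $H$ such that
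$Z\cap N\subseteq\gamma Z\gamma^{-1}$ for these four elements $\gamma$. Then
$\gamma^{-1}(Z\cap N)\gamma\subseteq Z\cap N$, so $Z\cap N$ is normal in $H$.

This normal subgroup fixes $o$, so it fixes $g^jo$ for every $j$. It also
contains a nonzero power of $h$. By Lemma~\ref{l:ray}, that power commutes with
a nonzero power of $g$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:powers}]
The first assertion follows from Lemma~\ref{l:complete} and (F1). By
Lemma~\ref{l:antitorus}, Proposition~\ref{p:dichotomy} applies to $g=a_0^m$ and
$h=b_1^n$.
\end{proof}

\subsection{Products of more trees}

\thrank*

\begin{proof}
Let $p_1,\dots,p_r$ be distinct odd primes. Take the group
$\Gamma_{p_1}\times\dots\times\Gamma_{p_r}$ and the elements
$g=(a_0,\dots,a_0)$ and $h=(b_1,\dots,b_1)$. Put $H=\langle g^m,h^n\rangle$. Let
$U$ (respectively, $V$) be the subgroup of elements of $H$ all of whose
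coordinates lie in the corresponding copies of $F_A$ (respectively, $F_B$). A
subscript $i$ denotes projection to the $i$th factor.

As in \eqref{e:conj}, there is a nonzero multiple $s$ of $m$ such that
$h^{-n}g^sh^n\in U$. Put
\[
w=[g^s,\,h^{-n}g^sh^n]\in U .
\]
By Lemma~\ref{l:antitorus}, the maps $\rho(a_0^s)$ and
$\rho(b_1^{-n}a_0^sb_1^n)$ have different unique fixed points. So $\rho(w_i)$ is
a nontrivial translation, of order $p_i$, for every $i$. In particular each
$U_i$ is nonabelian. Interchanging the roles of $g^m$ and $h^n$ gives an element
of $V$ with the same property, and each $V_i$ is nonabelian.

Fix $i$, and let $\bar w=w^q$, where $q=\prod_{j\ne i}p_j$. Then
$\bar w_j\in K_A$ for $j\ne i$, while $\rho(\bar w_i)$ is a nontrivial
translation. Let $M$ be the second derived subgroup of $V$. All coordinates of
elements of $M$ lie in the copies of $K_B$, and $M_i$ is a nonabelian normal
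subgroup of $V_i$.

We claim that $\bar w_i$ does not centralize $M_i$. Suppose that it does. By
Lemma~\ref{l:axes}, it fixes pointwise the axis in $T_B$ of every nontrivial
element of $M_i$. The union of these axes is invariant under $b_1^n\in V_i$. By
Lemma~\ref{l:ray}, $\bar w_i$ then commutes with a nonzero power of $b_1$. This
is impossible, since a nontrivial translation does not commute with a map that
has a unique fixed point.

Choose $k\in M$ such that $k_i$ does not commute with $\bar w_i$. By
Lemma~\ref{l:kernel}, the $i$th coordinate of $[\bar w,k]$ is a nontrivial
element of $K_B$, and all other coordinates are trivial. Thus the intersection
of $H$ with the $i$th copy of $K_B$ is a nontrivial normal subgroup of $V_i$. It
is therefore a nonabelian free group. By symmetry, the same holds for the $i$th
copy of $K_A$. By Lemma~\ref{l:kernel}, these $2r$ subgroups generate their
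direct product.
\end{proof}

\section{Equations}\label{s:equations}

In this section we prove our undecidability result.

\thequations*

From now on $p=3$. We write $F_a=\langle a_0,a_1,a_2\rangle$ and
$F_b=\langle b_0,b_1,b_2\rangle$.

\subsection{Words as polynomials}

For $w\in F_a$ and $v\in F_b$, let $w\cdot v$ be the unique element of $F_b$ such
that $wv\in(w\cdot v)F_a$ in $\Gamma_3$. Let $\cP$ be the set of positive words
in $b_0,b_1,b_2$, including the empty word. To the word
$v=b_{y_0}\cdots b_{y_{n-1}}\in\cP$ we associate the polynomial
$\widehat v=\sum_i y_it^i$. The \emph{sum} $v+v'$ of two positive words of equal
length is obtained by adding their indices in $\FF_3$, position by position.

\begin{lemma}\label{l:action}
\begin{enumerate}
\item If $w\in F_a$ and $v\in\cP$ has length $n$, then $w\cdot v$ is a positive
word of length $n$, and
$\widehat{w\cdot v}\equiv\rho(w)(\widehat v)\pmod{t^n}$.
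\item For every $w_0\in F_a$, the map $\rho([a_0,w_0])$ is a translation. For
every $n$, each residue class modulo $t^n$ is represented by such a translation.
\end{enumerate}
\end{lemma}

\begin{proof}
Congruences are taken in the ring of rational functions regular at $t=0$.

(1) The first assertion is (F4). Write $wv=v'w'$, with $v'=w\cdot v$. Since
$\rho(v)(Y)=\widehat v+t^nY$, and similarly for $v'$, evaluation at $Y=0$ gives
\[
\rho(w)(\widehat v)=\widehat{v'}+t^n\rho(w')(0).
\]

(2) Commutators in $\Aff$ are translations. The map $\rho(a_0^ja_1a_0^{-j-1})$
is the translation by $u^j/(1-t)$. Hence, for every polynomial $f$ over $\FF_3$,
there is $w_0\in F_a$ such that $\rho(w_0)$ is the translation by $f(u)/(1-t)$.
Then $\rho([a_0,w_0])$ is the translation by $(u-1)f(u)/(1-t)$. The function
$u+1=t/(1-t)$ has a simple zero at $0$, so $f(u)$ takes all values modulo $t^n$.
The factor $(u-1)/(1-t)$ does not vanish at $0$, and the claim follows.
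\end{proof}

\subsection{The group $\Lambda$}

Put $A=\{a_0,a_1,a_2,c,e\}$ and $B=\{b_0,b_1,b_2,d_1,d_2\}$. Let $\Lambda$ have
generators $A\cup B$, the nine relations of $\Gamma_3$, and the sixteen relations
\begin{gather*}
cb_y=b_yc,\qquad eb_0=b_0e,\qquad eb_1=b_1e,\qquad eb_2=b_2^{-1}e,\\
d_ia_x=a_xd_i,\qquad d_ic=c^{-1}d_i,\qquad d_ie=e^{-1}d_i,
\end{gather*}
where $x,y\in\FF_3$ and $i=1,2$. Each new square involves one pair of letters and
supplies all four corners for that pair. So this is a complete square
presentation, and $\Lambda$ acts as stated in Theorem~\ref{t:equations}. By (F3),
the natural map $\Gamma_3=F_aF_b\to\Lambda$ is injective.

Call a positive word \emph{binary} if it does not contain $b_2$.

\begin{lemma}\label{l:dioph}
The following are Diophantine over $\Lambda$: the subgroup $\langle b_0\rangle$,
the set $\cP$, the set of binary words, and the set of triples $(v_1,v_2,v_3)$ of
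positive words of equal length with $v_1+v_2=v_3$.
\end{lemma}

\begin{proof}
\emph{Subgroups.} An element commuting with $d_1$ and $d_2$ fixes $o_B$ by
Lemma~\ref{l:axes}, so it lies in $F_A$. Conjugation by $d_i$ fixes the letters
$a_x$ and inverts $c$ and $e$. Hence the common centralizer of $d_1,d_2$ is
exactly $F_a$, and $F_a$ is Diophantine.

In the same way, the common centralizer $C$ of $c$ and $e^2$ satisfies
$F_b\subseteq C\subseteq F_B$. Since $F_B$ is free, the elements of $C$ commuting
with $b_0$ form the subgroup $\langle b_0\rangle$.

\smallskip
\emph{The action.} Let $w\in F_a$ and $v\in F_b$. By uniqueness in (F3), an
element $v'\in\Lambda$ equals $w\cdot v$ if and only if $v'\in C$ and
$v'^{-1}wv\in F_a$. We may therefore use the expression $w\cdot v$ in Diophantine
conditions whenever $w$ and $v$ are constrained to lie in $F_a$ and $F_b$.

\smallskip
\emph{Positive words.} The set
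$\cS=\{w\cdot z: w\in F_a,\ z\in\langle b_0\rangle\}$ is Diophantine. It contains
$\cP$ by Lemma~\ref{l:action}, and it is contained in $\cP\cup\cP^{-1}$ by (F4).
If $v\in\cP^{-1}$ is nonempty, then at least one of $b_0v$, $b_1v$ is a reduced
word with exponents of both signs. Consequently
\[
\cP=\{v:\ v\in\cS,\ b_0v\in\cS,\ b_1v\in\cS\}.
\]
A positive word is binary if and only if it commutes with $e$.

\smallskip
\emph{Addition.} Let $v_1,v_2,v_3\in\cP$. By Lemma~\ref{l:action}, these words
have equal length and satisfy $v_1+v_2=v_3$ if and only if there are
$z\in\langle b_0\rangle$ and $w_0,w_1\in F_a$ with
\[
v_1=w_1\cdot z,\qquad v_2=[a_0,w_0]\cdot z,\qquad v_3=[a_0,w_0]\cdot v_1 .
\]
Indeed, the first condition says that $z=b_0^n$ with $n=|v_1|$. The second says
that $|v_2|=n$ and that $\rho([a_0,w_0])$ translates by $\widehat{v_2}$ modulo
$t^n$. The third applies this translation to $v_1$.
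\end{proof}

\subsection{Proof of Theorem~\ref{t:equations}}

Let $\Theta$ be an instance of the finite tiling problem, with blank tile
$\theta_0$. Introduce unknowns $X_\theta$ $(\theta\in\Theta)$, $R$ and $O$. We
require them to be binary words with
\[
X_\theta+O=X_\theta\quad(\theta\in\Theta),\qquad R+O=R .
\]
This says that they all have the same length $L$ and that $O=b_0^L$.

For each nonwhite color $\kappa$, let $N_\kappa$ be the sum of $O$ and of those
$X_\theta$ for which the north side of $\theta$ has color $\kappa$. Define
$S_\kappa,E_\kappa,W_\kappa$ in the same way for the other three sides. Take
further unknowns $z\in\cP\cap\langle b_0\rangle$ and $v,v'\in\cP$, and impose the
following conditions for all nonwhite $\kappa$.

\begin{enumerate}
\item The word $X_\theta+X_{\theta'}$ is binary whenever $\theta\ne\theta'$, and
$\sum_{\theta}X_\theta$ commutes with $b_1$.
\item $X_{\theta_0}=v\,b_0\,v'$.
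\item $R$ commutes with $b_1z$.
\item $S_\kappa\,b_0z=b_0z\,N_\kappa$.
\item $W_\kappa\,b_0=b_0\,E_\kappa$, and $R+W_\kappa$ is binary.
\end{enumerate}

By Lemma~\ref{l:dioph}, all these requirements amount to a finite system of
equations over $\Lambda$, which can be computed from $\Theta$.

Consider a solution. By (1), at each position $i\in\{0,\dots,L-1\}$ exactly one
word $X_\theta$ has the letter $b_1$. Call the corresponding tile $\theta(i)$.
Then $N_\kappa$ has the letter $b_1$ exactly at the positions where the north
side of $\theta(i)$ has color $\kappa$, and it has $b_0$ elsewhere. The same
holds for the other sides. By (2), $L\ge1$ and some $\theta(i)$ is nonblank.

Put $n=|z|+1$. The word $b_1z=b_1b_0^{n-1}$ is not a proper power, so (3) gives
$R=(b_1b_0^{n-1})^m$ and $L=mn$ for some $m\ge1$. Place the tiles
$\theta(0),\dots,\theta(L-1)$ in $m$ rows of length $n$, from left to right,
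starting with the bottom row.

Compare letters in (4). The first $n$ letters say that the bottom of the
rectangle is white, and the last $n$ say that its top is white. The remaining
letters say that the north side of $\theta(i)$ matches the south side of
$\theta(i+n)$.

The equation in (5) says that the east side of $\theta(i)$ matches the west side
of $\theta(i+1)$, that the west side of $\theta(0)$ is white, and that the east
side of $\theta(L-1)$ is white. The second part of (5) says that every row begins
with a white side. Hence every row also ends with a white side. We have obtained
a tiled rectangle with white boundary that contains a nonblank tile.

Conversely, take such a rectangle, with $m$ rows of length $n$. Let $X_\theta$
record the positions of $\theta$ in the above order, and put $z=b_0^{n-1}$,
$R=(b_1z)^m$ and $O=b_0^{mn}$. The word $X_{\theta_0}$ contains $b_0$, which
provides $v$ and $v'$. All the conditions then hold.

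So the system has a solution in $\Lambda$ if and only if $\Theta$ is a positive
instance of the finite tiling problem. Since that problem is undecidable,
Theorem~\ref{t:equations} follows. \qed

\end{document}
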